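\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\sm}{\setminus}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\vol}{vol}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\title{Knotting of Confined and Collapsed Random Polygons}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the closed polygon through $n$ independent uniform points of a cube has any given knot type with a probability that decays faster than every exponential in $n$. This proves a strong form of the Frisch--Wasserman--Delbr\"uck conjecture for confined polygons.

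The same method shows that a Gaussian polygon conditioned on its knot type does not collapse: it occupies a volume proportional to $n$. We deduce the lower bound in the knot entropy conjecture for Gaussian polygons, up to a bounded shift of the length: every prime summand raises the probability by a factor of order at least $n$.
\end{abstract}

\maketitle

\section{Introduction and Statement of Results}

A random closed polygon in $\R^3$ is the simplest model of a ring polymer. The basic question about its topology is how likely it is to have a given knot type $K$ when the number $n$ of edges is large. Frisch and Wasserman \cite{FW} and Delbr\"uck \cite{De} conjectured that long rings are knotted with probability tending to one. For lattice polygons this was proved, with an exponential rate, by Sumners and Whittington \cite{SW} and by Pippenger \cite{Pi}. For polygons with Gaussian edges, Diao, Pippenger and Sumners \cite{DPS} obtained a stretched exponential rate.

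All these proofs find a small ball that meets the polygon in a single knotted arc. This breaks down when the polygon is confined to a fixed container, because then a typical ball is crossed by many other edges. The standard example is the \emph{random jump model}, in which the vertices are independent and uniform in a cube or a ball. Simulations indicate that knot probabilities decay very fast in this model \cite{Mi,ABD}; see the survey \cite{EZ} for a discussion of the conjecture in this setting. For the related Petaluma model, Even-Zohar, Hass, Linial and Nowik \cite{EHLN} proved polynomial decay. Our first result says that under confinement the decay is faster than every exponential.

\begin{theorem}[Superexponential Knotting under Confinement]\label{Thm:A}
Let the $n$ vertices of a polygon be chosen in a fixed bounded subset of $\R^3$, with a joint density bounded by $C^n$ for some constant $C$. Then for every knot type $K$,
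\[
\frac1n\log \mathbb P(\text{the polygon has type }K)\to-\infty .
\]
\end{theorem}

We prove this in Section~\ref{Sec:Collapse}. It covers the random jump model, as well as Gaussian polygons confined to a ball.

Crowded configurations are also an obstacle for polygons that are not confined. Let $p_n(K)$ be the probability that a Gaussian $n$-gon has type $K$, and denote the unknot by $0_1$. Des Cloizeaux \cite{dC} predicted that fixing the knot type acts like an excluded volume. However, a Gaussian polygon can be squeezed into a volume $o(n)$ at a cost of only $e^{-o(n)}$. So it is not even clear that conditioning on the rare event of having type $K$ does not make the polygon collapse. Let $\vol(P)$ be the number of cubes of the unit grid that contain a vertex of $P$.

\begin{theorem}[No Collapse at Fixed Knot Type]\label{Thm:B}
For every knot type $K$ there is a $c>0$ so that, for large $n$, a Gaussian $n$-gon conditioned to have type $K$ satisfies $\vol(P)\ge cn$ with probability at least $1-e^{-cn}$. In particular, its radius of gyration is at least of order $n^{1/3}$.
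\end{theorem}

The \emph{knot entropy conjecture} predicts that $p_n(K)$ is comparable to $n^fp_n(0_1)$, where $f$ is the number of prime summands of $K$. It goes back to Deguchi and Tsurusaki \cite{DT} and to Orlandini, Tesi, Janse van Rensburg and Whittington \cite{OT}, and there is extensive numerical evidence for it \cite{XT,CD}. Beaton et al.\ \cite{BI} proved it for polygons in the $2\times1$ lattice tube. We obtain one half of it in unconfined space.

\begin{theorem}[Every Summand Gains a Factor $n$]\label{Thm:C}
For every knot type $K$ and every non-trivial knot type $L$ there are $k\in\mathbb N$ and $c>0$ with $p_{n+k}(K\#L)\ge c\,n\,p_n(K)$ for all large $n$. Consequently, if $K$ has $f$ prime summands, then there are $k$ and $c>0$ so that for all large $n$
\[
p_{n+k}(K)\ge c\,n^f\,p_n(0_1).
\]
\end{theorem}

Theorems~\ref{Thm:B} and~\ref{Thm:C} are proved in Section~\ref{Sec:Summands}. We do not prove the matching upper bound, nor that all knot types have the same exponential rate, nor the swelling exponent predicted in \cite{dC}. Our proofs use that the vertices have a joint density, so they do not cover equilateral polygons.

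Section~\ref{Sec:Definitions} contains the definitions and an overview of the argument. The main topological construction is in Section~\ref{Sec:Tangle}: a tangle in a solid torus that cannot be closed up to an unlink, although each of its strands has only one essential bend. In Section~\ref{Sec:Free} we show that, near a random closed curve, a Seifert surface rarely joins different parts of the polygon. Section~\ref{Sec:Collapse} combines these two facts, and in Section~\ref{Sec:Summands} we use the resulting free space to insert knots.

\section{Definitions}\label{Sec:Definitions}

An $n$-gon $P$ has vertices $x_i$ and edges $e_i=[x_i,x_{i+1}]$, where $i\in\Z/n\Z$. We fix a knot type $K$ of genus $g$. For every polygon of type $K$ we choose, in any way, a piecewise linear Seifert surface $S$ of genus $g$. We write $N_r(X)$ for the closed $r$-neighborhood of $X$. The letter $C$ denotes constants that do not depend on $n$.

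Let $\varphi$ be the standard Gaussian density on $\R^3$. The \emph{Gaussian $n$-gon} has $x_0=0$ and density $(2\pi n)^{3/2}\prod_i\varphi(x_{i+1}-x_i)$. This is at most $n^{3/2}$ times the density of the Gaussian \emph{walk} $x_0,\dots,x_{n-1}$. We call an event \emph{$\kappa$-negligible} if its probability is at most $e^{-\kappa n}$ for all large $n$. Since $\sum|e_i|^2$ has a $\chi^2$-distribution, for every $\kappa$ there is a $C$ so that
\begin{equation}\label{Eq:Energy}
\sum|e_i|^2\le Cn
\end{equation}
outside a $\kappa$-negligible event.

\begin{lemma}[Coincidences Are Rare]\label{Lem:Rare}
For all $\kappa,\eps,D>0$ there are $v,\rho>0$ so that the following events are $\kappa$-negligible, uniformly in the data.
\begin{itemize}
\item[a)] More than $\eps n$ of the events $F_i$ occur. Here $F_i$ is determined by $x_0,\dots,x_i$, and for the walk it has conditional probability at most $v$ given $x_0,\dots,x_{i-5}$.
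\item[b)] More than $\eps n$ edges $e_b$ come within $\rho$ of an edge on their list. Here the list of $e_b$ is determined by $x_0,\dots,x_{b-1}$, and it consists of at most $D$ edges $e_a$ with $a\le b-2$.
\end{itemize}
\end{lemma}

\begin{proof}
In a), some residue class modulo $5$ contains $\eps n/5$ of the indices, so the probability is at most $5n^{3/2}2^nv^{\eps n/5}$. For b), condition on $x_0,\dots,x_{b-1}$ and on the vector $x_{b+1}-x_b$, and project along $e_a$. The projection of $x_b$ must then fall into a set of area $2\rho|e_b|+\pi\rho^2$. So a) applies with $v=CD\rho$.
\end{proof}

The \emph{corner} at $i$ is the path $x_{i-1}x_ix_{i+1}$, and the \emph{extended corner} is the path $x_{i-2}\dots x_{i+2}$. For $\ell\ge4$ and $y\in(\R^3)^{\ell-3}$, let $\gamma(i,y)$ be the closed polygon with vertices $x_{i-1},x_i,x_{i+1},y_1,\dots,y_{\ell-3}$.

\begin{definition}[Free Corner]
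The pair $(i,y)$ is \emph{$r$-free} if the component of $S\cap N_r(\gamma(i,y))$ that contains $x_i$ meets $P$ only within the extended corner at $i$.
\end{definition}

This property persists when $r$ decreases.

\emph{Overview of the argument.} If many corners crowd into one cube, then their distribution has a density, unless a very unlikely event occurs. Suppose that overlapping corners from this distribution can be chained into a closed cycle. Near that cycle we then find free corners in any prescribed relative position, and the Seifert surface closes them up to an unlink. For a suitable position this is impossible. So there are no cycles, and the corners drift in one direction. A confined polygon cannot do this at all, and for a Gaussian polygon it costs a factor $1/2$ per edge.

\section{A Tangle That Does Not Close Up to an Unlink}\label{Sec:Tangle}

\begin{definition}[Closable Tangle]
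Let $V\subset\R^3$ be a solid torus and let $T$ be a union of $N$ disjoint properly embedded arcs in $V$, called \emph{strands}. We call $T$ \emph{closable} if there are $N$ disjoint arcs in $\partial V$, each joining the two ends of one strand, so that the resulting link is the $N$-component unlink.
\end{definition}

\emph{The model tangle.} Let $\ell\ge102$ be a multiple of $6$, and let
\[
V_0=(\R/\ell\Z)\times[-2,16]\times[-11,11],
\]
with coordinates $(\theta,s,h)$. We call $h$ the height. For even $j$ and $\theta=j\pm\tau$ with $0\le\tau\le1$, define three closed curves by
\[
A_1\colon(s,h)=(0,9-8\tau),\quad A_2\colon(s,h)=(4\tau-1,6),\quad A_3\colon(s,h)=(3-4\tau,4).
\]
Their projections to the $(\theta,s)$-annulus cross as follows:
\begin{equation}\label{Eq:Crossings}
A_2\text{ under }A_1\text{ at }\tau=\tfrac14,\quad A_3\text{ under }A_2\text{ at }\tau=\tfrac12,\quad A_1\text{ under }A_3\text{ at }\tau=\tfrac34 .
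\end{equation}
Cut $A_1$ where $\theta$ is an odd integer, and cut $A_2$ and $A_3$ where $\theta$ is an even integer. At each cut, move the two ends slightly apart in the $s$-direction. Every piece consists of two segments and lies over an interval $[j-1,j+1]$; we call $j$ its \emph{index}. These pieces form the \emph{first lane}. Their translates by $10$ in the $s$-direction form the \emph{second lane}. We add one more piece of index $1$, the \emph{fence}, with vertices $(0,5,10)$, $(1,15,10)$, $(2,15,10)$. It passes once over the entire second lane.

Next we add to every piece its mirror image in $\{h=0\}$, as in a symmetric union \cite{KT}. At each end we prolong the piece and its mirror image, over a very short continuation of their common projection, by two steep parallel segments. Either both segments run to the top of $V_0$ or both run to the bottom. For any such choices we call the result a \emph{model tangle} $T$.

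Every strand is monotone in $\theta$, and a cross-section $\{\theta=1/3\}$ meets $14$ strands. The vertical strip between a strand and its partner is called a \emph{curtain}. At a crossing, the lower curtain passes through the interior of the higher one. The \emph{slabs} are the $\ell/6$ parts of $V_0\sm T$ over the intervals $[6i+\frac13,6i+\frac{10}3]$. The $i$-th slab only involves strands with indices $6i,\dots,6i+4$. We base all fundamental groups on $\partial V_0$ and connect base points within $\partial V_0\sm T$.

Colorings that are constant on the boundary of a tangle are a known obstruction to embedding it in the unknot \cite{Kr,SWi}. We begin with such a coloring.

\begin{lemma}[Coloring the Model]\label{Lem:Coloring}
Let $\chi\colon\pi_1(V_0\sm T)\to\{\pm1\}$ be a homomorphism that sends all meridians of strands to $-1$. Then $\pi_1(V_0\sm T)$ has an affine action on $\F_7$ with linear part $\chi$, so that $\pi_1(\partial V_0\sm T)$ fixes $0$ but the group of no slab fixes $0$.
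\end{lemma}

\begin{proof}
Cut each curtain where it passes through a higher one. Suppose the parts are colored by elements of $\F_7$ so that the color changes from $c$ to $2a-c$ on passing through a part of color $a$. Assign to a loop the product of the reflections $z\mapsto2c-z$, taken over the parts that it crosses. The coloring rule says that a small loop around a double segment acts trivially, so this defines an action.

In the first lane, give the curtains of $A_1,A_2,A_3$ the colors $1,0,0$ near $\tau=0$. By \eqref{Eq:Crossings}, the color of $A_2$ changes to $2$, then that of $A_3$ changes to $4$, and then that of $A_1$ changes to $2\cdot4-1=0$. Thus all ends have color $0$. Give all other curtains the color $0$. The linear part $\chi_0$ of the resulting action sends all meridians to $-1$. Therefore $\chi/\chi_0$ factors through $\pi_1(V_0)=\Z$.

If $\chi=\chi_0$, we use this action. Otherwise, we treat the disk $\{\theta=10/3\}$ as an additional curtain of color $0$ that is higher than all others. This turns the linear part into $\chi$. The disk and the fence cut the second lane into two portions. We use the coloring above on one portion and its negative on the other, and we give the first lane and the fence the color $0$.

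In both cases, loops in $\partial V_0$ only cross parts of color $0$. Every slab contains a part of non-zero color. A loop that descends from the top of $V_0$ and encircles the upper edge of this part does not fix $0$.
\end{proof}

Unlinks have many colorings, so this alone is no obstruction. However, the colorings of an unlink can be deformed freely, while ours cannot.

\begin{proposition}[The Model Is Not Closable]\label{Prop:NotClosable}
A model tangle is not closable, for any embedding of $V_0$ as a tame solid torus $V\subset\R^3$.
\end{proposition}

\begin{proof}
Suppose that it closes up to an unlink $L$ with $N$ components, and push the closing arcs slightly out of $V$. The group $G=\pi_1(S^3\sm L)$ is free of rank $N$. Let $\Pi\subset G$ be the image of $\pi_1(\partial V\sm T)$. The loop in $\partial V$ around a closing arc is trivial in $G$. Hence $\Pi$ is generated by $N+2$ elements: two for the torus and one meridian for each closing arc.

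Let $\F$ be the algebraic closure of $\F_7$, and orient $L$. For $t\in(\F^*)^\ell$, let $\chi_t\colon G\to\F^*$ send the meridians of the strands of index $j$ to $t_j$. The affine actions $z\mapsto\chi_t(w)z+c(w)$ of $G$ are parametrized by the values of $c$ on a free basis. For each $w\in G$, the number $c(w)$ is linear in these values, and the coefficients are Laurent polynomials in $t$. Let
\[
X=\{(t,[c])\in(\F^*)^\ell\times\mathbb P^{N-1}(\F): c|_\Pi=0\}.
\]
This set is defined by $N+2$ equations. By Krull's theorem, each of its components has dimension at least $\ell-3$.

Let $X'\subset X$ be the open subset where $c$ vanishes identically on the group of no slab. It is not empty. Indeed, for $t=(-1,\dots,-1)$ take the action of Lemma~\ref{Lem:Coloring} inside $V$ and the linear action by $\chi_t$ outside $V$. They agree on $\partial V\sm T$, so they define an action of $G$. Thus $\dim X'\ge\ell-3$.

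We claim that the fibers of $X$ over $(\F^*)^\ell$ have dimension at most $13$. Since the strands are monotone in $\theta$ and start on $\partial V$, the group $\pi_1(V\sm T)$ is generated by $\pi_1(\partial V\sm T)$ and the $14$ meridians in one cross-section. So it suffices to show that $c=0$ whenever $c$ vanishes on $\pi_1(V\sm T)$. Let $V^+\supset L$ be a slight enlargement of $V$, with exterior $E$ in $S^3$. The group of the region between $\partial V$ and $\partial V^+$ has image $\Pi$, so only $\pi_1(E)$ remains to be considered. If $V^+$ is unknotted, then $\pi_1(E)$ is generated by $\pi_1(\partial E)$. If $V^+$ is knotted, then every unknot in $V^+$ has winding number zero \cite{Sch}, so $\chi_t$ is trivial on $\pi_1(E)$. In this case $c$ is a homomorphism on $\pi_1(E)$ that vanishes on a generator of $H_1(E)$. This proves the claim.

Finally, fix a slab, and call its intersection with $\partial V$ its side. Consider the cocycles $c$ on the group of the slab that vanish on the group of the side. They are the solutions of a finite linear system whose coefficients are Laurent polynomials in the five variables $t_j$ of this slab. The first homology of the slab is generated by meridians, and every strand in the slab has an end on the side. So there is no non-zero solution when all $t_j=1$. Hence non-zero solutions can only exist on a hypersurface in these five variables. Different slabs have disjoint sets of variables, and therefore
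\[
\dim X'\le\ell-\ell/6+13<\ell-3 ,
\]
a contradiction.
\end{proof}

A \emph{framed cycle} is a tuple $(a_j,b_j,c_j)_{j\in\Z/\ell\Z}$ of $3\ell$ points in $\R^3$. Its \emph{cycle} is the closed polygon $(a_j)$, and its \emph{$j$-th path} is $b_ja_{j-1}a_ja_{j+1}c_j$. We call the first and last edges of such a path its \emph{tails}.

\begin{lemma}[Finding the Model]\label{Lem:Finding}
Let $\mathcal G$ be a set of framed cycles of positive Lebesgue measure, and let $r>0$. Then there are a solid torus $V$ and finitely many paths that cross $\partial V$ transversally, meet $V$ in one arc each, and form a model tangle in $V$. Each of them is one of the paths of a member of $\mathcal G$ whose cycle $\gamma$ satisfies $V\subset N_r(\gamma)$.
\end{lemma}

\begin{proof}
Let $u$ be the vertical unit vector. Discarding a null set, we may assume that no four points of a framed cycle are coplanar and that no three lie in a vertical plane. Each edge of the cycle then has a horizontal unit normal pointing to its left. Let $m_j$ be the horizontal vector that has scalar product $1$ with the normals of both edges at $a_j$. We may also assume that no tail at $a_j$ lies in the plane spanned by $m_j$ and one of these edges, and that $\mathcal G$ is compact.

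Let $0<\delta'\ll\delta\ll1$. For $0\le\tau\le1$ put
\[
\Psi(j+\tau,s,h)=(1-\tau)(a_j+\delta'hm_j)+\tau(a_{j+1}+\delta'hm_{j+1})+\delta su .
\]
For small $\delta$, the image of $\{h=0\}$ is an embedded annulus made of vertical parallelograms. For small $\delta'$, the map $\Psi$ embeds $V_0$ as a thin neighborhood $V$ of this annulus.

For each piece $\sigma$ of the model, and each mirror image, define a map $\Phi_\sigma$ on framed cycles as follows. If $\sigma$ has index $j$, then $\Phi_\sigma$ replaces $a_{j-1},a_j,a_{j+1}$ by the $\Psi$-images of the three vertices of $\sigma$, and it changes nothing else. These finitely many maps tend to the identity in $C^1$ near $\mathcal G$ as $\delta,\delta'\to0$. As in the proof of Steinhaus' theorem, it follows that the measure of $\mathcal G\sm\Phi_\sigma^{-1}(\mathcal G)$ tends to zero. So there is a $z\in\mathcal G$ with $\Phi_\sigma(z)\in\mathcal G$ for all $\sigma$. We take the solid torus $V$ of $z$ and, for each $\sigma$ of index $j$, the $j$-th path of $\Phi_\sigma(z)$.

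In the coordinates $\Psi$, the two middle edges of this path converge to $\sigma$ as $\delta'\to0$. The tails meet the annulus only at their initial points and are not tangent to it. So they leave $V$ within distance $O(\delta')$ and do not return. At each end of a curtain, the two tails run to the same point $b_j$ or $c_j$. They bound a thin triangle that meets the curtains only along its base and leaves $V$ through the top or the bottom. Rotating these flaps about their bases is an isotopy to a model tangle. All smallness conditions are uniform on the compact set $\mathcal G$.
\end{proof}

\section{Most Corners Are Free}\label{Sec:Free}

The following lemma is a version of the fact that disjoint connected sets in a disk cannot interleave along its boundary.

\begin{lemma}[Few Alternations]\label{Lem:Alternations}
Consider $k$ disjoint compact connected subpolyhedra of $S$. Then there are at most $2k+4g$ disjoint arcs in $\partial S$ each of which joins two different ones.
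\end{lemma}

\begin{proof}
Suppose there are $a\ge1$ such arcs. Shrink them until their interiors miss all the subpolyhedra. Cap $S$ with a disk, and connect the midpoint of each arc to the center of the cap and to the subpolyhedra at its two ends. Contracting a tree in each subpolyhedron yields a simple bipartite graph with $3a$ edges and $a+k+1$ vertices on a closed surface of genus $g$. Euler's formula gives $3a\le2(a+k+1)-4+4g$.
\end{proof}

\begin{proposition}[Most Corners Are Free]\label{Prop:Free}
Let $\kappa,\eps,R>0$ and $\ell\ge4$. There is an $r>0$ so that, outside a $\kappa$-negligible event, every polygon of type $K$ has the following property. If $i$ is uniform and $y$ is uniform in $(x_i+[-R,R]^3)^{\ell-3}$, then $(i,y)$ is $r$-free with probability at least $1-10\eps$.
\end{proposition}

\begin{proof}
We discard finitely many $(\kappa+1)$-negligible events as we go along. In particular, we assume \eqref{Eq:Energy}. Fix an integer $q\ge3/\eps$.

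\emph{Step 1: finitely many regions.} By \eqref{Eq:Energy} and Lemma~\ref{Lem:Rare}, there are $M,\rho>0$ so that all but $\eps n$ indices $i$ are \emph{ordinary} in the following sense: the edges $e_{i-1},\dots,e_{i+q}$ have length at most $M$, and the corner at $i$ has distance at least $\rho$ from the corner at $j$ whenever $i+3\le j\le i+q$.

Independent random completions of two disjoint corners are almost surely disjoint. By compactness, there is a $\delta>0$ so that for all these $i$ and $j$ the curves $\gamma(i,y)$ and $\gamma(j,y')$ come within $10\delta$ of each other with probability less than $\eps^2$.

For ordinary $i$, take the closed cubes of the $\delta$-grid that meet $N_\delta(\gamma(i,y))$. Let $U(i,y)$ be their union, extended periodically with a fixed large period in $\delta\Z$ in all three directions. These sets belong to a finite family $\mathcal U$ that does not depend on $P$ or $n$. If the period is large enough, then for ordinary $i,j$ as above the sets $U(i,y)$ and $U(j,y')$ are disjoint whenever the two curves are $10\delta$ apart.

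\emph{Step 2: large components.} An edge $e$ meets any $U\in\mathcal U$ in at most $C(1+|e|)$ intervals. Call a component of $S\cap U$ \emph{large} if it meets more than $m$ edges of $P$, and \emph{small} otherwise. There are at most $Cn/m$ large components.

Call $i$ \emph{exceptional} if there are $j\in(i,i+q]$ and disjoint $U,U'\in\mathcal U$ so that $x_i$ and $x_j$ lie in large components of $S\cap U$ and $S\cap U'$, respectively. Apply Lemma~\ref{Lem:Alternations} to the large components for each disjoint pair $U,U'$. It shows that there are at most $C(n/m+1)$ exceptional indices. We fix $m$ so that this is less than $\eps n$ for large $n$.

Call an ordinary index $i$ \emph{tied} if, with probability greater than $\eps$ in $y$, the point $x_i$ lies in a large component of $S\cap U(i,y)$. If $i$ and some $j\in[i+3,i+q]$ are both tied, then $i$ is exceptional by Step~1. So among $q$ consecutive indices, at most three are tied and not exceptional. Hence at most $2\eps n$ indices are tied.

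\emph{Step 3: small components.} Call two edges \emph{related} if they meet a common small component of $S\cap U$ for some $U\in\mathcal U$. We claim that there are at most $C^n$ possibilities for this relation on $\Z/n\Z$, as $P$ and $S$ vary.

Indeed, for each $U$ the set $P\cap U$ consists of at most $Cn$ arcs, and there are at most $C^n$ ways to distribute their ends among the edges. Cap $S$ with a disk, and connect the center of the cap through each arc to a vertex in the component of $S\cap U$ that contains it. This gives a rooted map of genus at most $g$ that determines which arcs lie in the same component. The number of rooted maps of bounded genus is at most exponential in the number of edges \cite{BC}, and the claim follows.

An edge $e$ is related to at most $C(1+|e|)$ edges. By \eqref{Eq:Energy}, we can discard $\eps n$ edges, namely the very long ones and those related to them, so that every remaining edge, and every edge related to it, is related to at most $D$ edges. Here $D$ is a constant. Now apply Lemma~\ref{Lem:Rare}~b), with a larger $\kappa$ and a smaller $\eps$, to each of the $C^n$ possible relations, restricted to the edges that are related to at most $D$ edges.

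Let $E_i$ be the union of those edges outside the extended corner at $i$ that are related to both $e_{i-1}$ and $e_i$. We obtain a $\rho'>0$ so that, for all but $4\eps n$ indices $i$, the set $E_i$ consists of at most $D$ segments and has distance at least $\rho'$ from the corner at $i$. Such segments almost surely miss $\gamma(i,y)$. For ordinary $i$ only their parts in a bounded ball matter. So by compactness there is an $r\in(0,\delta)$ such that $E_i$ misses $N_r(\gamma(i,y))$ with probability at least $1-\eps$.

If this happens, and if $x_i$ lies in a small component of $S\cap U(i,y)$, then $(i,y)$ is $r$-free. The cases that we have excluded have total probability less than $10\eps$.
\end{proof}

\section{Confinement and Collapse}\label{Sec:Collapse}

\subsection{Crowded Cubes}

Fix a grid of cubes of integer side length $R$, each a union of unit cubes. For a polygon $P$ and a cube $Q$ of this grid, let $I(Q)=\{i:x_i\in Q\}$. The \emph{weight} of $Q$ is $|I(Q)|/n$, and $Q$ is \emph{occupied} if its weight is positive. Let $\nu_Q$ be the distribution on $(\R^3)^5$ of the extended corner at a uniform $i\in I(Q)$, read in a random direction. Here we translate so that $Q$ becomes $Q_0=[0,R)^3$.

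\begin{definition}[Good Sequence of Cubes]
Let $Q_n$ be cubes for polygons $P_n$ of type $K$. The sequence is \emph{good} if
\begin{itemize}
\item[a)] $|I(Q_n)|\to\infty$;
\item[b)] the measures $\nu_{Q_n}$ are tight, and all their weak limit points are absolutely continuous;
\item[c)] for every $\ell$, a uniform pair in $I(Q_n)\times Q_n^{\ell-3}$ is $r$-free with a probability that tends to $1$ when first $n\to\infty$ and then $r\to0$.
\end{itemize}
\end{definition}

We need a simple count. Suppose that \eqref{Eq:Energy} holds and that at most $k=o(n)$ cubes are occupied. Joining each occupied cube to the one from which it is first entered gives a rooted tree. The edges of this tree carry integer displacement vectors of total length at most $Cn$. So the number of possible sets of occupied cubes is at most
\begin{equation}\label{Eq:Cubes}
C^k\binom{Cn+3k}{3k}=e^{o(n)} .
\end{equation}

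\begin{lemma}[Most Cubes Are Good]\label{Lem:Good}
For infinitely many $n$, let $\mathcal E_n$ be an event of probability at least $e^{-\kappa n}$ that consists of polygons of type $K$ with $\vol(P)=o(n)$ uniformly. Then there are $P_n\in\mathcal E_n$ with the following property. If $\eta>0$ and $\mathcal Q_n$ are collections of cubes of total weight at least $\eta$, then there is a good sequence $Q_n\in\mathcal Q_n$.
\end{lemma}

\begin{proof}
For $k\ge1$ and a dyadic $\rho>0$, consider the following four functions of an occupied cube $Q$:
\begin{itemize}
\item[(1)] the indicator of $|I(Q)|\le k$;
\item[(2)] the $\nu_Q$-measure of the paths with an edge longer than $M_k$;
\item[(3)] the sum over $4\le\ell\le k$ of the proportions of pairs in $I(Q)\times Q^{\ell-3}$ that are not $r_k$-free;
\item[(4)] the maximum of $\nu_Q(Z)$ over all sets $Z\subset[-1/\rho,1/\rho]^{15}$ of volume at most $v_k$ that are unions of cells of the $\rho$-grid.
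\end{itemize}
We claim that $M_k,r_k,v_k>0$ can be chosen, independently of $\rho$, so that all four functions have weighted mean at most $4^{-k}$ on $\mathcal E_n$, outside a $(\kappa+1)$-negligible event.

For (1) this follows from $\vol(P)=o(n)$, for (2) from \eqref{Eq:Energy}, and for (3) from Proposition~\ref{Prop:Free}. For (4), there are only $e^{o(n)}$ ways to choose the occupied cubes together with a set $Z$ for each of them, by \eqref{Eq:Cubes}. Fix such a choice. Given the walk up to $x_{i-3}$, the probability that the extended corner at $i$, read in either direction, lies in the set chosen for the cube of $x_i$ is at most $Cv_k$. This is because the Gaussian density is summable over the cubes. Lemma~\ref{Lem:Rare}~a) now proves the claim.

Choose $P_n\in\mathcal E_n$ so that these bounds hold for $k\le k_n$ and $\rho=\rho_n$, where $k_n\to\infty$ and $\rho_n\to0$ sufficiently slowly. By Markov's inequality, the cubes on which one of the functions exceeds $2^{3-k}/\eta$ for some $k\le k_n$ have total weight at most $\eta/2$. Choose $Q_n\in\mathcal Q_n$ among the other cubes. Then (1) gives a), (2) gives tightness, and (3) gives c). Every compact null set is contained in the interior of a finite union of dyadic cells of volume at most $v_k$, so (4) gives absolute continuity.
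\end{proof}

For the next two statements, let $Q_n$ be a good sequence with $\nu_{Q_n}\to\nu$. Let $W\subset Q_0^3$ be the set on which the distribution of the three middle points under $\nu$ has positive density. We may take $W$ to be a Borel set that is invariant under reversal. An \emph{$\ell$-cycle} is a cyclic sequence $(a_j)\in Q_0^\ell$ with $(a_{j-1},a_j,a_{j+1})\in W$ for all $j$.

\begin{proposition}[No Cycles of Corners]\label{Prop:NoCycles}
For every $\ell\ge4$, the set of $\ell$-cycles has Lebesgue measure zero.
\end{proposition}

\begin{proof}
Suppose not. Then there is a cycle all of whose triples are density points of $W$. If we traverse it $102$ times and perturb all vertices slightly and independently, then we obtain a cycle with positive probability. So we may assume that $\ell$ is a multiple of $102$.

Consider the distribution of an extended corner from $I(Q_n)$ together with a uniform completion $y$, and restrict it to the $r$-free pairs. Along a subsequence, these measures converge for every $r=1/k$. Let $Z_r$ be the support of the limit. The limits are dominated by the product of $\nu$ with the uniform measure on $Q_0^{\ell-3}$, and their masses tend to $1$ as $r\to0$. So the increasing union of the $Z_r$ has full product measure. Since $\nu$ is absolutely continuous, Fubini's theorem gives an $r$ for which the framed cycles with
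\[
(b_j,a_{j-1},a_j,a_{j+1},c_j;\ a_{j+2},\dots,a_{j-2})\in Z_r\quad\text{for all }j
\]
form a set $\mathcal G$ of positive Lebesgue measure. Lemma~\ref{Lem:Finding}, applied to $\mathcal G$ and $r/2$, gives a solid torus $V$ and paths that form a model tangle in $V$. The latter property is stable under small perturbations.

Every neighborhood of a point of $Z_r$ contains $r$-free pairs $(i,y)$ for a number of indices $i$ that tends to infinity with $n$. So for large $n$ we can approximate each of our paths by $6g+1$ extended corners of $P_n$, all of them pairwise disjoint, so that each has an $r$-free completion with $V\subset N_r(\gamma(i,y))$. We perturb $\partial V$ to be transverse to the Seifert surface $S$.

Each of these extended corners meets $V$ in a single arc $\sigma$. By freeness, the component of $S\cap V$ that contains $\sigma$ meets $\partial S$ only in $\sigma$. Its boundary circle through $\sigma$ is therefore the union of $\sigma$ and one arc in $\partial V$.

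These circles are disjoint, and all of them touch $\partial S$. The non-contractible ones fall into at most $3g$ isotopy classes in $S$. Each class contains at most two of them, because the middle one of three parallel circles cannot touch $\partial S$. So for each path we can select an approximation whose circle bounds a disk in $S$. Such a disk meets $\partial S$ only in its own arc $\sigma$. Hence the disks are not nested, and so they are disjoint. We have closed up a model tangle to an unlink, contrary to Proposition~\ref{Prop:NotClosable}.
\end{proof}

\begin{lemma}[Drift]\label{Lem:Drift}
There is a bounded measurable function $H$ on $Q_0^2$ with the following property. For $\nu$-almost every path, any four consecutive vertices $a,b,c,d$ in $Q_0$, read in either direction, satisfy
\[
H(a,b)\ge H(b,c)\ge H(c,d)\quad\text{and}\quad H(a,b)>H(c,d).
\]
\end{lemma}

\begin{proof}
For $e=(a,b)$, $e'=(c,d)$ and $m\ge0$, let $k_m(e,e')$ be the measure of the set of $z\in Q_0^m$ for which all consecutive triples of $a,b,z_1,\dots,z_m,c,d$ lie in $W$. For $m=0$ this is $0$ or $1$. Put $F(e)=\{e':\sum_mk_m(e,e')>0\}$, and let $H(e)$ be the measure of $F(e)$. We have
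\[
k_{m+1}((a,b),e')=\int1_W(a,b,z)\,k_m((b,z),e')\,dz .
\]
By Fubini's theorem, $F(b,c)\sm F(a,b)$ is a null set for almost all $(a,b,c)\in W$. In particular, $H(a,b)\ge H(b,c)$.

Suppose that the pairs with $k_0(e,e')=1$ and $H(e)=H(e')$ have positive measure. Then for some $e$ there is a set $B\subset F(e)$ of positive measure so that $F(e')=F(e)$ up to a null set for all $e'\in B$. Almost all $e',e''\in B$ thus satisfy $e''\in F(e')$ and $e'\in F(e'')$. Hence $\iint k_m(e',e'')k_{m'}(e'',e')>0$ for some $m$ and $m'$. This contradicts Proposition~\ref{Prop:NoCycles} with $\ell=m+m'+4$.

Finally, three consecutive vertices of $P_n$ in $Q_n$ always form the corner at an index in $I(Q_n)$. So $\nu$-almost surely all consecutive triples in $Q_0$ lie in $W$. The lemma follows because $\nu$ is absolutely continuous.
\end{proof}

\subsection{Confined Polygons}

\begin{proof}[Proof of Theorem~\ref{Thm:A}]
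Translate so that $x_0=0$. Then all vertices lie in the interior of one cube $Q$ of a suitable fixed grid, and on such polygons the Gaussian density is at least $C^{-n}$. If the theorem fails, then for some $\kappa$ and infinitely many $n$ the Gaussian $n$-gon lies in $Q$ and has type $K$ with probability at least $e^{-\kappa n}$.

By Lemma~\ref{Lem:Good}, there are such polygons for which $Q_n=Q$ is a good sequence. Pass to a limit $\nu$. Since all indices belong to $I(Q)$, the first and third edges of a path have the same distribution under $\nu$. So $H$ has the same mean on both of them, contrary to Lemma~\ref{Lem:Drift}.
\end{proof}

\begin{remark}
A polygon on which some coordinate has only one local maximum is unknotted. In the random jump model the unknot therefore has probability at least $2^{n-2}/(n-1)!$. Our proof gives no explicit rate, and we do not know whether $n^{-n+o(n)}$ is the true order.
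\end{remark}

\subsection{Collapsed Polygons}

\begin{theorem}[The Cost of Collapse]\label{Thm:Cost}
For every knot type $K$ and every $\eps>0$ there is a $c>0$ so that, for large $n$, the Gaussian $n$-gon has type $K$ and $\vol(P)\le cn$ with probability at most $(\frac12+\eps)^n$.
\end{theorem}

\begin{proof}
Otherwise there are, for infinitely many $n$, events $\mathcal E_n$ of probability at least $(\frac12+\eps)^n$ on which $P$ has type $K$ and $\vol(P)=o(n)$. We may assume \eqref{Eq:Energy}. Let $\eta>0$ be small in terms of $\eps$. If $R$ is large, then by averaging each polygon has a grid of side $R$ for which at most $\eta n$ edges join different cubes. There are only $R^3$ grids. Losing a constant factor in probability and passing to a subsequence, we may assume that the grid is always the same.

A \emph{sign rule} of mesh $\rho$ on a cube $Q$ is an antisymmetric function $o\colon Q^2\to\{-1,0,1\}$ that is constant on products of cells of the $\rho$-grid. Four consecutive vertices $a,b,c,d\in Q$ \emph{violate} it unless $o(a,b)\le o(b,c)\le o(c,d)$ and these three signs are not all zero.

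Fix a dyadic $\rho$. We first bound the probability that $P\in\mathcal E_n$ admits sign rules of mesh $\rho$ on its occupied cubes with at most $\eta n$ violations. By \eqref{Eq:Cubes}, there are $e^{o(n)}$ choices for the cubes and the rules. Fix one of them and extend $o$ by zero to $\R^3\times\R^3$. The cyclic sequence of the signs of the edges has $O(\eta n)$ descents, and hence $O(\eta n)$ changes. It has $O(\eta n)$ triples of consecutive zeros, and hence $O(\eta n)$ zeros. There are $e^{O(\eta\log(1/\eta))n}$ such sequences.

Let $T_s$ be the operator on $L^2(\R^3)$ with kernel $\varphi(x-y)1_{\{o(x,y)=s\}}$. Then $\|T_0\|\le1$ and $T_{-1}=T_1^*$. The kernel of $T_1+T_1^*$ is at most $\varphi(x-y)$, so
\[
|\langle T_1f,f\rangle|\le\tfrac12\langle(T_1+T_1^*)|f|,|f|\rangle\le\tfrac12\|f\|^2 .
\]
The numerical radius $w$ of an operator satisfies $\|T^k\|\le2w(T^k)\le2w(T)^k$; see \cite{Pe}. Therefore $\|T_{\pm1}^k\|\le2^{1-k}$. A given sequence $(s_i)$ of signs as above thus has probability at most
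\[
(2\pi n)^{3/2}\langle\varphi,T_{s_1}\cdots T_{s_{n-2}}\varphi\rangle\le2^{-n+O(\eta n)} .
\]
For small $\eta$, the total is less than $(\frac12+\frac\eps2)^n$ when $n$ is large. So we may remove all these polygons from $\mathcal E_n$, for a mesh $\rho_n$ that tends to zero slowly.

For each remaining polygon, consider the cubes $Q$ on which every sign rule of mesh $\rho_n$ has at least $\frac\eta2|I(Q)|$ violations. They have total weight at least $\eta/2$. By Lemma~\ref{Lem:Good} we find a good sequence $Q_n$ among them, and we may assume that $\nu_{Q_n}\to\nu$.

With $H$ as in Lemma~\ref{Lem:Drift}, the antisymmetric function $H(b,a)-H(a,b)$ almost surely does not decrease from one edge to the next, and it increases strictly over two steps. So its sign is almost surely not violated. Since $\nu$ is absolutely continuous, we can approximate this sign by a sign rule of fixed dyadic mesh that is violated with $\nu$-probability less than $\eta/4$. For large $n$ this rule also has mesh $\rho_n$, and it has fewer than $\frac\eta2|I(Q_n)|$ violations on $Q_n$. This is a contradiction.
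\end{proof}

\section{Adding a Summand}\label{Sec:Summands}

To use Theorem~\ref{Thm:Cost}, we need to know that being unknotted costs less than a factor $1/2$ per edge.

\begin{lemma}[A Lower Bound for the Unknot]\label{Lem:Lower}
We have $p_n(0_1)\ge n^{-C}6^{-n/3}$ for large $n$. Note that $6^{-1/3}>0.55$.
\end{lemma}

\begin{proof}
Call three consecutive steps of a real Gaussian walk a \emph{block} if the walk is smallest at their start and largest at their end. This happens if all three steps are positive, or if only the middle one is negative and it is the shortest. So the probability is $\frac18+\frac1{24}=\frac16$.

Write $n=6k+1+j$ with $2\le j\le7$, and follow the polygon for $3k$ steps from $x_0$ in both directions. We impose three conditions.

First, in the first coordinate both walks consist of $k$ blocks and end in the same unit interval. Given the blocks, a walk ends in $[0,Cn]$ with probability at least $1/2$. So by the Cauchy--Schwarz inequality this condition has probability at least $6^{-2k}/(Cn)$.

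Second, in the second coordinate one walk stays positive and the other stays negative, and the second and third coordinates of both endpoints lie in $[-1,1]$. This costs a power of $n$, because a sequence with positive sum has a cyclic shift whose partial sums are all positive.

Third, the first coordinates of the remaining $j$ vertices exceed all others and have only one local maximum. Moreover, the two remaining vertices that are adjacent to the walks have the same sign in the second coordinate as their walk. This costs a constant factor.

In each block, the triangle spanned by the first three vertices is not pierced by the polygon. We can therefore delete the second vertex of every block by an isotopy. After this the first coordinate has only one local maximum, so the polygon is unknotted.
\end{proof}

Call an edge \emph{$r$-clear} if its length is in $[r,1/r]$, if the angles at its two ends are at least $r$, and if it has distance at least $r$ from all edges that are not adjacent to it.

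\begin{lemma}[Volume Gives Room]\label{Lem:Room}
For all $\kappa,c>0$ there is an $r>0$ so that, outside a $\kappa$-negligible event, every polygon with $\vol(P)\ge cn$ has at least $cn/2$ edges that are $r$-clear.
\end{lemma}

\begin{proof}
Assume \eqref{Eq:Energy}, and mark one vertex $x_i$ in each occupied unit cube. An edge $e$ passes within distance $d$ of at most $C_d(1+|e|)$ marks. So we can choose $M\ge1$, then $M'\ge M$, and then $D$, so that each of the following conditions fails for at most $cn/10$ marks $x_i$:
\begin{itemize}
\item $|e_i|\le M$;
\item every edge $e_b$ within distance $M+1$ of $x_i$ has $|e_{b-1}|,|e_b|\le M'$;
\item at most $D$ edges pass within distance $10M'$ of $x_i$.
\end{itemize}
Let the list of $e_b$ consist of the edges $e_a$ with $a\le b-2$ that pass within $3M'$ of $x_{b-1}$, provided there are at most $D$ of them. Otherwise let it be empty.

Suppose a mark $x_i$ satisfies all three conditions and $e_i$ comes within $r\le1$ of a non-adjacent edge. Then the later of the two edges comes within $r$ of an edge on its list. Each such edge accounts for a bounded number of marks. By Lemma~\ref{Lem:Rare}~b), for small $r$ this affects at most $cn/10$ marks. By Lemma~\ref{Lem:Rare}~a), the same holds for lengths and angles less than $r$.
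\end{proof}

The last step is an insertion argument in the manner of Kesten \cite{Ke}.

\begin{proof}[Proof of Theorems~\ref{Thm:B} and~\ref{Thm:C}]
Assume first that $p_n(K)\ge0.55^n$ for large $n$. Then Theorem~\ref{Thm:B} for $K$ follows from Theorem~\ref{Thm:Cost} with $\eps=0.01$. By Lemma~\ref{Lem:Room}, there are $r,c>0$ so that the polygons of type $K$ with at least $cn$ edges that are $r$-clear have probability at least $p_n(K)/2$.

There is an $r'>0$, depending only on $r$, so that the ball of radius $4r'$ around the midpoint of an $r$-clear edge meets no other edge. Fix a polygonal arc that ties the knot $L$. Insert a copy of it into the clear edge within the concentric ball of radius $r'$, using $k=k(L)$ new vertices. Each new vertex may be moved within a ball whose radius depends only on $r$ and $L$. The result still has type $K\#L$, the ball of radius $r'$ still meets it in an arc of type $L$, and the ball of radius $3r'$ meets only the $k+1$ new edges. The insertion multiplies the Gaussian density by a factor that is bounded below.

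Conversely, suppose that one $(n+k)$-gon arises from insertions at several places that have no edges in common. Then the corresponding balls of radius $r'$ are disjoint, and each of them contains a summand $L$. By additivity of the genus, their number is at most the genus of $K\#L$. So every $(n+k)$-gon arises from a bounded number of insertions. Summing over all clear edges and integrating, we obtain $p_{n+k}(K\#L)\ge c'n\,p_n(K)$ for some $c'>0$.

By Lemma~\ref{Lem:Lower}, our assumption holds for the unknot. The inequality just proved then gives $p_n(L)\ge n^{-C}6^{-n/3}$ for every $L$ and all large $n$. So the assumption holds for every knot type. The second statement of Theorem~\ref{Thm:C} follows by adding one prime summand at a time.
\end{proof}

\begin{remark}
Inserting a single vertex near the midpoint of a clear edge shows in the same way that $p_{n+1}(0_1)\ge c\,p_n(0_1)$. The increments of $\log p_n(0_1)$ are thus bounded below, and their partial sums are bounded above. So for every $\eps>0$ the inequality $p_n(K)\ge c_\eps n^fp_n(0_1)$ holds, without a shift, on a set of $n$ of lower density at least $1-\eps$.
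\end{remark}

\begin{thebibliography}{99}

\bibitem{ABD} J. Arsuaga et al., \emph{Sampling large random knots in a confined space}. J. Phys. A \textbf{40} (2007).

\bibitem{BI} N. R. Beaton, K. Ishihara, M. Atapour, J. W. Eng, M. Vazquez, K. Shimokawa, C. E. Soteros, \emph{Entanglement statistics of polymers in a lattice tube and unknotting of 4-plats}. arXiv:2204.06186.

\bibitem{BC} E. A. Bender, E. R. Canfield, \emph{The asymptotic number of rooted maps on a surface}. J. Combin. Theory Ser. A \textbf{43} (1986).

\bibitem{CD} J. Cantarella, T. Deguchi, H. Schumacher, C. Shonkwiler, E. Uehara, \emph{Random knotting in very long off-lattice self-avoiding polygons}. arXiv:2601.04102.

\bibitem{dC} J. des Cloizeaux, \emph{Ring polymers in solution: topological effects}. J. Physique Lett. \textbf{42} (1981).

\bibitem{DT} T. Deguchi, K. Tsurusaki, \emph{Universality of random knotting}. Phys. Rev. E \textbf{55} (1997).

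\bibitem{De} M. Delbr\"uck, \emph{Knotting problems in biology}. Proc. Sympos. Appl. Math. \textbf{14} (1962).

\bibitem{DPS} Y. Diao, N. Pippenger, D. W. Sumners, \emph{On random knots}. J. Knot Theory Ramifications \textbf{3} (1994).

\bibitem{EZ} C. Even-Zohar, \emph{Models of random knots}. J. Appl. Comput. Topol. \textbf{1} (2017).

\bibitem{EHLN} C. Even-Zohar, J. Hass, N. Linial, T. Nowik, \emph{The distribution of knots in the Petaluma model}. Algebr. Geom. Topol. \textbf{18} (2018).

\bibitem{FW} H. L. Frisch, E. Wasserman, \emph{Chemical topology}. J. Amer. Chem. Soc. \textbf{83} (1961).

\bibitem{Ke} H. Kesten, \emph{On the number of self-avoiding walks}. J. Math. Phys. \textbf{4} (1963).

\bibitem{KT} S. Kinoshita, H. Terasaka, \emph{On unions of knots}. Osaka Math. J. \textbf{9} (1957).

\bibitem{Kr} D. A. Krebes, \emph{An obstruction to embedding 4-tangles in links}. J. Knot Theory Ramifications \textbf{8} (1999).

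\bibitem{Mi} K. C. Millett, \emph{Monte Carlo explorations of polygonal knot spaces}. In: Knots in Hellas '98, World Scientific, 2000.

\bibitem{OT} E. Orlandini, M. C. Tesi, E. J. Janse van Rensburg, S. G. Whittington, \emph{Asymptotics of knotted lattice polygons}. J. Phys. A \textbf{31} (1998).

\bibitem{Pe} C. Pearcy, \emph{An elementary proof of the power inequality for the numerical radius}. Michigan Math. J. \textbf{13} (1966).

\bibitem{Pi} N. Pippenger, \emph{Knots in random walks}. Discrete Appl. Math. \textbf{25} (1989).

\bibitem{Sch} H. Schubert, \emph{Knoten und Vollringe}. Acta Math. \textbf{90} (1953).

\bibitem{SWi} D. S. Silver, S. G. Williams, \emph{Virtual tangles and a theorem of Krebes}. J. Knot Theory Ramifications \textbf{8} (1999).

\bibitem{SW} D. W. Sumners, S. G. Whittington, \emph{Knots in self-avoiding walks}. J. Phys. A \textbf{21} (1988).

\bibitem{XT} A. Xiong, A. J. Taylor, M. R. Dennis, S. G. Whittington, \emph{Knot probabilities in equilateral random polygons}. arXiv:2108.07197.

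\end{thebibliography}

\end{document}
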